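\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\PSL}{PSL}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}

\title{Surface subgroups of lattices in buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a hyperbolic group acting geometrically on a building is virtually free or contains a quasiconvex closed surface subgroup.
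This answers Gromov's surface subgroup question for these groups, including the Kazhdan lattices in triangular hyperbolic buildings.
For every uniform lattice in a Fuchsian building, we show that periodic apartments are dense.
Both results follow from a closing theorem for Markov colorings of the hyperbolic plane.
\end{abstract}

\keywords{surface subgroups, hyperbolic groups, buildings, periodic apartments, local-to-global principles}

\maketitle

\section{Introduction}

Closed surface subgroups are difficult to find in a group that comes with neither a linear representation nor a splitting.
Gromov asked whether every one-ended hyperbolic group contains one.
The answer is yes for closed hyperbolic $3$-manifold groups \cite{KM12}, Coxeter groups \cite{GLR04}, random groups \cite{CW15}, and graphs of free groups with cyclic edge groups \cite{Wil18}.
Surface subgroups have also been found in many uniform lattices of Lie groups \cite{Ham15,KLM24,LY26}.
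This paper concerns the question for uniform lattices in buildings.

A \emph{Fuchsian building} is a union of hyperbolic planes, its \emph{apartments}, each tiled by copies of a compact Coxeter polygon.
An apartment is \emph{periodic} for a lattice if its stabilizer acts cocompactly on it, and it then provides a surface subgroup.
Periodic apartments are plentiful in Euclidean buildings \cite{BB95}, where they can be obtained from centralizers.
In Fuchsian buildings they have been constructed in particular examples \cite{Vdo05}.
Surface subgroups are also known for certain families whose chambers have many sides \cite{FT12}, where separability of quasiconvex subgroups \cite{Hag06,Ago13} reduces the problem to a single lattice.
That route depends on cubulation, and it is unavailable for the many lattices in triangular buildings that have property (T) \cite{BS97}.
Kangaslampi and Vdovina \cite{KV17} examined $23$ torsion-free lattices in triangular buildings by computer.
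They found that most have no periodic apartment of genus two, and suggested these as candidates for lattices with no periodic apartment at all.

\medskip

In this article we settle the question for all locally finite buildings of finite rank.
Theorem \ref{thm:trichotomy} states that \emph{a group acting geometrically on such a building is virtually free, contains $\Z^2$, or contains an undistorted closed hyperbolic surface group}.
In particular, Gromov's question has a positive answer for hyperbolic groups acting geometrically on buildings.
This extends the dichotomy of Gordon-Long-Reid \cite{GLR04} from Coxeter groups to all uniform building lattices.
Theorem \ref{thm:planes} shows moreover that \emph{periodic apartments are dense for every uniform lattice in every Fuchsian building}.
We make no assumption on thickness, on the size of the automorphism group, or on residual finiteness.

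\medskip

The approach has parallels with the local-to-global principle for straight and spaced sequences of Kapovich-Leeb-Porti \cite{KLP25}, in the form used by Riestenberg \cite{Rie24} to certify Anosov representations.
There, an angle measured at one point detects transversality and determines the distance to a parallel set.
This local information propagates along a sequence and forces root distances to add up.
Two of our steps are similar.
In a building, Weyl distances add up exactly along a straight sequence.
Two convex pieces of apartments that agree along a geodesic cut therefore fit together, and a random apartment has a Markov property (Lemma \ref{lem:cut}).
In the hyperbolic plane, a classical identity, which is the case $d=2$ of the angle-to-distance formula of \cite{Rie24}, gives a criterion for joining widely spaced pieces which tolerates errors of a fixed size (Lemma \ref{lem:spacing}).
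The core of the paper is Theorem \ref{thm:main}, which deduces from the Markov property alone that periodic configurations are dense.

Like Kahn-Markovic \cite{KM12}, we assemble a closed surface from pieces with geodesic boundary.
Our doubled triangles are versions of their pairs of connected tripods, see also \cite{KLM24}.
The difficulty is that every closed geodesic must bound exactly as many pieces on its left as on its right.
The same difficulty arises in the Ehrenpreis conjecture, where Kahn-Markovic \cite{KM15} resolve it by a quantitative theory of good pants homology.
We argue by duality instead.
If the pieces cannot be balanced, then some function on closed geodesics is nonnegative on all boundaries and positive on one.
Lemma \ref{lem:caps} shows that such a function grows at most linearly with length.
At scale $T$, an average over triangles in the style of Gromov-Thurston smearing is balanced up to an error of order $e^{-T}$.
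Since $Te^{-T}\to0$, the function must vanish on all boundaries.
Passing from real weights to finite objects by linear programming is a familiar step, see \cite{Bow09,Wil18}.

\medskip

Bowen \cite{Bow09} proved that a subshift of finite type over a free group has a periodic point if it has an invariant measure.
He observed that surface groups require an additional hypothesis, and Theorem \ref{thm:main} supplies one.
Our proof gives no bound on the genus.
In hyperbolic buildings of dimension at least three it produces periodic planes, and says nothing about periodic apartments.

\section{Building reminders}

For background on Coxeter groups and buildings we refer to \cite{AB08,Dav08}.

\subsection{The Weyl distance}

Let $(W,S)$ be a Coxeter system with $S$ finite, and write $|w|$ for word length.
We view a building of type $W$ as a set $\Delta$ of chambers with a Weyl distance $\delta\colon\Delta\times\Delta\to W$.
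The group $W$ is itself a building, with $\delta(v,w)=v^{-1}w$.
All buildings in this paper are locally finite, meaning that panels are finite.

A group $\Gamma$ acts \emph{geometrically} on $\Delta$ if it acts by automorphisms with finite chamber stabilizers and finitely many orbits of chambers.
Then orbit maps are quasi-isometries from $\Gamma$ to $(\Delta,|\delta|)$.
After passing to a subgroup of finite index, we always assume that $\Gamma$ preserves $\delta$.

A map from a subset $A\subset W$ to $\Delta$ is \emph{isometric} if it preserves $\delta$.
Apartments are the images of isometric maps defined on all of $W$.
A wall \emph{cuts} $A$ if $A$ has elements on both sides of it.
The convex hull $\conv(A)$ is the intersection of the half-spaces containing $A$, or equivalently the closure of $A$ under taking minimal galleries.
It is cut by the same walls as $A$, and it is finite when $A$ is.
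We use the following standard facts \cite[Chapter 5]{AB08}.
\begin{itemize}
\item[(B1)] If $\delta(x,y)=v$, $\delta(y,z)=w$ and $|vw|=|v|+|w|$, then $\delta(x,z)=vw$.
\item[(B2)] An isometric map defined on $A$ extends to $W$, and the extension is unique on $\conv(A)$.
\item[(B3)] Panels of $\Delta$ that lie along the same wall of an apartment have the same cardinality.
\end{itemize}

\subsection{Weights}

Let $A\subset W$ be finite and nonempty, and let $\sigma\colon A\to\Delta$ be isometric.
Extend $\sigma$ to $\conv(A)$.
Each wall $M$ cutting $A$ separates two adjacent elements of $\conv(A)$.
Let $q(\sigma,M)+1$ be the cardinality of the panel containing their images, which is well defined by (B2) and (B3).
Set
\[ m(\sigma)=\prod_{M\text{ cuts }A} q(\sigma,M)^{-1}, \]
and set $m(\sigma)=0$ if $\sigma$ is not isometric.

\begin{lemma}[Consistency of weights]\label{lem:consistency}
Let $A\subset A'$ be finite and nonempty.
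An isometric map $\sigma\colon A\to\Delta$ has finitely many isometric extensions to $A'$, and their weights sum to $m(\sigma)$.
\end{lemma}

\begin{proof}
By (B2) we may replace any set by its convex hull.
By induction it then suffices to treat the case where $A$ is convex and $A'=A\cup\{ws\}$, with $w\in A$, $s\in S$ and $ws\notin A$.
The wall $M$ between $w$ and $ws$ does not cut $A$, by convexity, and it is the only wall that cuts $A'$ but not $A$.
Thus $|v^{-1}ws|=|v^{-1}w|+1$ for all $v\in A$.
By (B1), the isometric extensions are obtained by sending $ws$ to any chamber other than $\sigma(w)$ in the $s$-panel of $\sigma(w)$.
If there are $q$ such chambers, each extension has weight $m(\sigma)/q$.
\end{proof}

\subsection{Planes in hyperbolic buildings}\label{sec:planes}

Suppose that $W$ is generated by the reflections in the facets of a compact Coxeter polytope in $\HH^n$, where $n\ge2$.
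Let $P\cong\HH^2$ be the plane spanned by a $2$-dimensional face, so $P=\HH^n$ if $n=2$.
Then $P$ is tiled by $2$-faces of chambers, and we let $\cT$ be the set of these closed tiles.
An element of $W$ taking one tile to another preserves $P$, so the stabilizer of $P$ acts cocompactly on $P$.

Fix a component $\Omega$ of the complement of the walls containing $P$.
Each tile lies in exactly one chamber contained in $\overline\Omega$, and this identifies $\cT$ with a subset of $W$.
A wall separates two elements of $\cT$ if and only if it meets $P$ in a line separating the two tiles.
Choose a torsion-free subgroup $\Lambda$ of finite index in the stabilizer of $P$ which preserves $\Omega$ and the orientation of $P$.
It is a closed surface group.

For $K\subset P$, let $\cT(K)$ be the set of tiles meeting $K$.
A \emph{cut} of a compact convex set $K$ is given by a geodesic $\ell$ meeting $K$.
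We write $K_1,K_2$ for the intersections of $K$ with the two closed half-planes bounded by $\ell$, and $K_0=K\cap\ell$.
Since tiles are convex,
\[ \cT(K)=\cT(K_1)\cup\cT(K_2)\quad\text{and}\quad\cT(K_0)=\cT(K_1)\cap\cT(K_2). \]

\begin{lemma}[Straightness across a cut]\label{lem:cut}
Let $\sigma\colon\cT(K)\to\Delta$ be any map, and let $\sigma_i$ be its restriction to $\cT(K_i)$.
Then $m(\sigma)m(\sigma_0)=m(\sigma_1)m(\sigma_2)$.
\end{lemma}

\begin{proof}
Both sides vanish unless $\sigma_1$ and $\sigma_2$ are isometric, so assume that they are.
For $i=1,2$ let $\tau_i\in\cT(K_i)$ and $p_i\in\tau_i\cap K_i$.
The segment $p_1p_2$ contains a point $p_0\in K_0$.
Approximate $p_1p_2$ by segments joining interior points of $\tau_1$ and $\tau_2$, and choose points on them converging to $p_0$.
Infinitely many of these points lie in one tile $\tau_0$, which then belongs to $\cT(K_0)$.
No wall separates $\tau_0$ from both $\tau_1$ and $\tau_2$, so
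$|\delta(\tau_1,\tau_2)|=|\delta(\tau_1,\tau_0)|+|\delta(\tau_0,\tau_2)|$.
By (B1), $\sigma$ preserves $\delta(\tau_1,\tau_2)$.
Hence $\sigma$ is isometric.

The walls cutting $\cT(K)$ are those that meet $P$ in a line which meets $K$.
Such a line meets $K_1$ or $K_2$, and it meets both exactly when it meets $K_0$.
The formula follows.
\end{proof}

\section{Colored surfaces}

In this section we isolate the properties of $m$ that we need, and we reduce the construction of closed surfaces to a linear equation.

\subsection{Markov weights}

Let $\Lambda$ be a torsion-free cocompact lattice in $H=\PSL(2,\R)$, and let $\cT$ be a locally finite $\Lambda$-invariant tiling of $\HH^2$ by compact convex polygons.
Let $\Gamma$ be a countable group acting on a set $\cA$ with finite stabilizers and finitely many orbits.
A \emph{coloring} of $K\subset\HH^2$ is a map $\cT(K)\to\cA$.
The group $\Pi=\Lambda\times\Gamma$ acts on $\HH^2$ through $\Lambda$, and on colorings by $((\lambda,\gamma)\sigma)(\lambda\tau)=\gamma\sigma(\tau)$.

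\begin{definition}[Markov weight]\label{def:markov}
A \emph{Markov weight} assigns numbers $m(\sigma)\ge0$, not all zero, to the colorings of nonempty compact convex sets, so that:
\begin{itemize}
\item[(M1)] $m$ is $\Pi$-invariant.
\item[(M2)] If $K\subset K'$, then a coloring $\sigma$ of $K$ has finitely many extensions to $K'$ of positive weight, and their weights sum to $m(\sigma)$.
\item[(M3)] For every cut of $K$ and every coloring $\sigma$ of $K$, we have $m(\sigma)m(\sigma_0)=m(\sigma_1)m(\sigma_2)$.
\end{itemize}
A coloring of a closed convex set is \emph{admissible} if its restriction to each nonempty compact convex subset has positive weight.
\end{definition}

Lemmas \ref{lem:consistency} and \ref{lem:cut} provide a Markov weight with $\cA=\Delta$, whose admissible colorings are the isometric maps.
For any Markov weight, (M2) and a diagonal argument show that an admissible coloring of a closed convex set extends admissibly to $\HH^2$.

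We make two reductions.
First, choose a free $\Gamma$-set $\cA'$ with an equivariant surjection to $\cA$ that has finite fibers.
Divide the weight of each $\cA$-coloring equally among its lifts to $\cA'$.
This gives a Markov weight whose admissible colorings are the lifts of the original ones.
So we may assume that $\Gamma$ acts freely on $\cA$.

The sum of the weights of the $\Gamma$-orbits of colorings of $K$ is then finite and independent of $K$, and we normalize it to be $1$.
A \emph{random coloring} of $K$ is an orbit chosen with these probabilities.
They define a $\Lambda$-invariant probability measure $\mu$ on the space $Y$ of $\Gamma$-orbits of admissible colorings of $\HH^2$.
Axiom (M3) says that the colorings of $K_1$ and $K_2$ are independent given that of $K_0$.

\begin{lemma}[Ergodic components]\label{lem:ergodic}
For every tile $\tau$, a $\Lambda$-invariant function $f\in L^2(Y,\mu)$ depends only on the orbit of the color of $\tau$.
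\end{lemma}

\begin{proof}
We may take $f$ real.
Let $\E_\tau$ denote conditional expectation given the color of $\tau$.
Approximate $f$ within $\epsilon$ by a function of the coloring of a ball $D$.
By invariance, the same can be done with any translate $\lambda D$.
Take a geodesic through an interior point $p$ of $\tau$, and translates $D_-,D_+$ of $D$ close to its two ideal endpoints.
Their convex hull meets the perpendicular geodesic at $p$ in a segment interior to $\tau$.
By (M3), the corresponding approximations $f_\pm$ satisfy $\langle f_-,f_+\rangle=\langle\E_\tau f_-,\E_\tau f_+\rangle$.
Letting $\epsilon\to0$ gives $\|f\|=\|\E_\tau f\|$, so $f=\E_\tau f$.
\end{proof}

Thus $\mu$ has finitely many ergodic components, and the component of an admissible coloring can be read from any one tile.
Setting the weights to zero outside one component again gives a Markov weight.
This is our second reduction.
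\emph{Until the end of Section \ref{sec:angles} we assume that $\Gamma$ acts freely on $\cA$ and that $\mu$ is ergodic.}

\subsection{Gluing}

Let $F$ be a compact connected oriented hyperbolic surface whose boundary is piecewise geodesic and convex, or empty.
Its developing map identifies the universal cover with a closed convex set $\widetilde F\subset\HH^2$.
We call $F$ a \emph{colored surface} if it is equipped with a homomorphism $\pi_1F\to\Pi$ whose first component is the holonomy, and with an admissible coloring of $\widetilde F$ invariant under the image.
These data are taken up to the action of $\Pi$.
Finite covers of colored surfaces are colored surfaces.

\begin{lemma}[Local-to-global]\label{lem:gluing}
Glue finitely many colored surfaces along disjoint geodesic arcs or circles in their boundaries, using elements of $\Pi$ that match the colorings of those arcs or circles.
If the resulting oriented surface has convex boundary, then its components are colored surfaces.
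\end{lemma}

\begin{proof}
Developing with the gluing elements gives a homomorphism to $\Pi$ and a convex set in $\HH^2$.
This set is divided into colored convex pieces by a locally finite family of disjoint chords.
A tile meeting two pieces meets every chord between them, so the colorings of the pieces combine.
A compact convex subset is divided by only finitely many chords.
Its coloring has positive weight by (M3) and induction on their number.
\end{proof}

\subsection{Curves and boundaries}

A \emph{curve} is the $\Pi$-orbit of an oriented geodesic together with an admissible coloring of it whose stabilizer in $\Pi$ is nontrivial.
The stabilizer embeds in $\Lambda$, so it is infinite cyclic.
The \emph{length} $|c|$ of the curve is the translation length of a generator.
Lengths are bounded below by the systole of $\Lambda\backslash\HH^2$.
No curve equals its reverse, because $\Lambda$ is torsion-free.
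Let $\cC$ be the real vector space generated by the curves, with the reverse of $c$ identified with $-c$.

Let $F$ be a colored surface with $\chi(F)<0$.
Orient each boundary component so that $F$ lies on its left.
It is homotopic to a closed geodesic in $F$, which covers a curve with some degree.
Let $\partial F\in\cC$ be the sum of these curves, weighted by the degrees.
The closed geodesics bound the convex core of $F$, a colored surface with the same value of $\partial F$.

We will use the following fact about covers.
\begin{equation}\label{eq:covers}
\parbox{0.85\textwidth}{Given an integer $n_b\ge4$ for each boundary component $b$ of $F$, there is a finite cover of $F$ in which every boundary component over $b$ has degree $n_b$.}
\end{equation}
Indeed, fill in each $b$ by a disk with a cone point of order $n_b$.
The resulting orbifold is hyperbolic, so it is finitely covered by a surface.

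\begin{lemma}[Closing up]\label{lem:closing}
Suppose that $\sum_{i=1}^r t_i\,\partial F_i=0$, where $t_i>0$ and $\chi(F_i)<0$.
Then some closed colored surface contains a finite cover of the convex core of $F_1$.
\end{lemma}

\begin{proof}
Pass to convex cores.
By \eqref{eq:covers}, we may replace the $F_i$ by finite covers, and rescale the $t_i$, so that all boundary components cover their curves with one common degree.
The vectors $\partial F_i$ have integer coordinates, so the $t_i$ can be replaced by positive integers.
Take $t_i$ copies of $F_i$.
Each curve now occurs as often as its reverse, so the boundary components can be glued in pairs.
Apply Lemma \ref{lem:gluing}.
\end{proof}

\section{Angles and gates}\label{sec:angles}

We now construct colored surfaces with boundary.
The main output of this section is the linear bound in Lemma \ref{lem:caps}.

\subsection{From angles to convexity}

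Identify $H$ with the unit tangent bundle of $\HH^2$, with its Sasaki metric $d$, and call its elements \emph{frames}.
We write $xa_t$ for the geodesic flow, $x^+$ for the forward endpoint of $x$, and $\bar x$ for the reversed vector.
Let $N<H$ be the stable horocyclic subgroup, so that $d(xa_t,xna_t)=O(e^{-t})$ for $t\ge0$ and $n$ in a compact subset of $N$.

The \emph{gate} $g(x)$ is the geodesic segment of length $2$ perpendicular to $x$ and centered at its base point.
The \emph{back} $B(x)$ consists of the points strictly behind the line containing $g(x)$ whose nearest point on that line is interior to $g(x)$.
It is open and convex.
The half-plane on the other side of that line is the \emph{front} of $x$.

\begin{definition}[Opposite frames]
Frames $x,y$ are \emph{opposite} if $g(y)\subset B(x)$ and $g(x)\subset B(y)$.
A \emph{strip} $e=(x,y,\sigma)$ consists of opposite frames and an admissible coloring of the convex hull of their gates.
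Its \emph{length} $|e|$ is the distance between the base points, and its \emph{reverse} is $\bar e=(y,x,\sigma)$.
\end{definition}

A strip is a quadrilateral with four acute angles, having the two gates as sides.
The fronts of opposite frames have disjoint closures in $\HH^2\cup\partial\HH^2$, since no triangle has two obtuse angles.
Conversely, if a convex set lies behind a gate and has that gate as a side with two acute angles, then the rest of the set lies in the back of the gate.

\begin{lemma}[Spacing gives opposition]\label{lem:spacing}
There are constants $\eta\in(0,1)$ and $T_0$ with the following properties.
\begin{enumerate}
\item Let $y$ be a frame, and let $E$ be a closed subset of $\HH^2\cup\partial\HH^2$ missing $y^+$.
If $T$ is large enough, depending only on $y^{-1}E$, then $E\cap\HH^2\subset B(z)$ whenever $d(z,ya_T)\le\eta$.
\item If $T\ge T_0$, $d(x,y)\le\eta$ and $d(z,ya_T)\le\eta$, then $\bar x$ and $z$ are opposite.
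\end{enumerate}
\end{lemma}

\begin{proof}
A geodesic at distance $r$ from a point subtends there an angle $\theta$ with
\[ \cos\theta+2\sech^2 r=1. \]
This classical identity is the case $d=2$ of the angle-to-distance formula in \cite{Rie24}.
The two geodesics that bound $B(x)$ laterally have distance $1$ from the base point of $x$, so each subtends an angle less than $\pi/2$.
Hence $B(x)$ contains every point seen within angle $\pi/4$ of $\bar x$.
We may therefore choose $\eta$ so that, whenever $d(x,x')\le\eta$, the set $B(x')$ contains every point at distance at least $1$ from $x$ that is seen within angle $\pi/8$ of $\bar x$.

As $T\to\infty$, the set $E$ recedes from $ya_T$ and is seen within an angle tending to $0$ of the backward direction.
This proves (1).
In (2), the gate $g(x)$ lies within distance $2$ of $y$, so $g(x)\subset B(z)$ by (1).
The gate $g(z)$ is far from $y$ and is seen within a small angle of $y$.
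Since $d(\bar x,\bar y)\le\eta$, it lies in $B(\bar x)$.
\end{proof}

In particular, suppose that $y_1,\dots,y_k$ have distinct forward endpoints.
For large $T$, any frames $z_i$ with $d(z_i,y_ia_T)\le\eta$ are pairwise opposite and have the cyclic order of the points $y_i^+$.
To see this, apply (1) to the closed $2$-neighborhoods of the other rays.
The required size of $T$ is locally uniform in $(y_i)$ and is unchanged by the action of $H$.

\subsection{Bands}

A \emph{colored frame} is a frame together with an admissible coloring of its gate.
The group $\Pi$ acts freely on colored frames.

\begin{lemma}[Connecting two gates]\label{lem:bands}
For any colored frames $x,x'$ there are $\pi\in\Pi$ and a strip $(\bar x,\pi\bar x',\sigma)$ whose coloring extends those of $x$ and $\pi x'$.
\end{lemma}

\begin{proof}
Since $\mu$ is ergodic, $H$ acts ergodically on $\Lambda\backslash(H\times Y)$ by right multiplication on the first factor.
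By the Howe-Moore theorem \cite{HM79}, the flow $a_t$ is mixing.
Let $U$ be the image of the set of pairs $(y,\sigma)$ with $d(y,x)\le\eta$ and with $\sigma$ extending the coloring of $x$.
Define $U'$ in the same way from $\bar x'$.
Both sets have positive measure, so $Ua_T$ meets $U'$ for some $T\ge T_0$.
This gives $y$, $\sigma$ and $\pi$ with $d(y,x)\le\eta$ and $d(ya_T,\pi\bar x')\le\eta$, such that $\sigma$ extends the colorings of $x$ and $\pi x'$.
Now apply Lemma \ref{lem:spacing}(2).
\end{proof}

Fix a $\Lambda$-invariant set $\cZ\subset H$, finite modulo $\Lambda$, whose open $\eta$-balls cover $H$.
There are finitely many $\Pi$-orbits of colored frames with frame in $\cZ$.
For each ordered pair of orbits, fix one strip as in Lemma \ref{lem:bands} and call it their \emph{band}.

Let $e=(x,y,\sigma)$ and $e'=(x',y',\sigma')$ be strips with frames in $\cZ$.
Join $x$ to $x'$ by their band, and $y$ to $y'$ by theirs.
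Two acute angles meet at each corner, so the result is a colored annulus by Lemma \ref{lem:gluing}.
Orient its core geodesic to cross $e$ from $x$ to $y$.
This geodesic covers a curve, and we let $c(e,e')\in\cC$ be that curve multiplied by the degree.
It depends only on the $\Pi$-orbits of $e$ and $e'$.
The core geodesic has length at most $|e|+|e'|+O(1)$, and
\begin{equation}\label{eq:flip}
c(\bar e,\bar e')=-c(e,e').
\end{equation}

\subsection{Hubs and doubling}

\begin{definition}[Hub]
A \emph{hub with $k$ gates}, where $k\ge3$, is a colored surface of one of the following two kinds.
\begin{enumerate}
\item A \emph{polygon} is the convex hull of the gates of $k$ pairwise opposite frames.
If $k=3$ we call it a \emph{triangle}.
\item A \emph{crown} is an annulus whose universal cover is the convex hull of a geodesic $\ell$ and a periodic family of gates on one side of $\ell$, with $k$ gates per period.
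We require that the frames are pairwise opposite and that $\ell$ lies in the back of each.
\end{enumerate}
\end{definition}

Each gate of a hub $Z$ is a side with two acute angles.
The \emph{edges} of $Z$ are the $k$ strips spanned by consecutive gates, directed by the boundary orientation.
For a crown, let $\partial_0Z\in\cC$ be the boundary component covered by $\ell$, with its boundary orientation and degree.
For a polygon, set $\partial_0Z=0$.

\begin{lemma}[Doubling]\label{lem:doubling}
Let $Z,Z'$ be hubs with $k$ gates each, whose frames lie in $\cZ$.
Number the frames $x_i$ of $Z$ in the boundary order and the frames $x_i'$ of $Z'$ in the reverse order.
Let $e_i$ be the strip from $x_i$ to $x_{i+1}$, and $e_i'$ the strip from $x_i'$ to $x_{i+1}'$.
Then there is a colored surface $F\supset Z$ with $\chi(F)<0$ and
\[ \partial F=\partial_0Z+\partial_0Z'+\sum_{i=1}^k c(e_i,e_i'). \]
\end{lemma}

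\begin{proof}
Join $x_i$ to $x_i'$ by their band, for each $i$.
The result has convex boundary and Euler characteristic at most $2-k$.
It is a colored surface by Lemma \ref{lem:gluing}.
The $i$th new boundary component runs along $e_i$, a band, $e_i'$ backwards, and another band.
The annulus defining $c(e_i,e_i')$ maps to $F$ by a local isometry that preserves colors and carries a boundary circle to this component.
So the two determine the same colored closed geodesic.
\end{proof}

\subsection{Caps}

\begin{lemma}[Periodic extension]\label{lem:periodic}
For each $D$ there is an integer $n_0(D)$ with the following property.
Let $1\ne\pi\in\Pi$ preserve an admissibly colored oriented geodesic $\ell$.
Let $R\supset\ell$ be a closed convex $\pi$-invariant set within distance $D$ of $\ell$.
Then, for some $1\le n\le n_0(D)$, the coloring extends to a $\pi^n$-invariant admissible coloring of $R$.
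\end{lemma}

\begin{proof}
Take any admissible extension $\sigma$ to $R$.
Let $s$ be the intersection of $R$ with the perpendicular to $\ell$ at a point $p$.
The colorings $\pi^{-j}\sigma$ of $s$ all agree on the tiles containing $p$.
By (M2) and the finiteness of the number of orbits of colored tiles, they take at most $n_0(D)$ values.
Thus two of them agree, for indices $j$ and $j+n$ with $1\le n\le n_0(D)$.
Repeat the part of $\sigma$ between $\pi^js$ and $\pi^{j+n}s$ periodically.
The result is admissible by (M3), as in Lemma \ref{lem:gluing}, and it is unchanged on $\ell$.
\end{proof}

Let $\cP\subset\cC$ be the cone of nonnegative real combinations of the vectors $\partial F$, where $F$ ranges over colored surfaces with $\chi(F)<0$.

\begin{lemma}[Linear cost of a cap]\label{lem:caps}
There are a finite-dimensional normed subspace $V\subset\cC$ and a constant $C$ such that, for every curve $c$, some $v\in V$ satisfies
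\[ c+v\in\cP\quad\text{and}\quad\|v\|\le C|c|. \]
\end{lemma}

\begin{proof}
Represent $c$ by a colored geodesic $\ell$, and let $\pi$ be the positive generator of its stabilizer.
Put $k=\lceil|c|\rceil+2$.
Place frames $y_j$ along $\ell$ at spacing $|c|/k$, perpendicular to $\ell$ and pointing to its left.
The spacing is at most $1$ and is bounded below independently of $c$.
By Lemma \ref{lem:spacing}(1), there is $D$ independent of $c$ such that any frames $z_j$ within $\eta$ of $y_ja_D$ are pairwise opposite and have $\ell$ in their backs.
Choose such frames in $\cZ$, equivariantly under $\pi$.

The convex hull of $\ell$ and these gates lies within $D+2$ of $\ell$.
Lemma \ref{lem:periodic} gives a crown $Z$ with $nk$ gates and $\partial_0Z=nc$.
Applying Lemma \ref{lem:doubling} to two copies of $Z$, we obtain
\[ 2nc+\sum_{i=1}^{nk}c(e_i,e_i')\in\cP. \]
All the strips here have frames in $\cZ$ and length at most $2D+3$.
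There are finitely many $\Pi$-orbits of such strips.
Let $V$ be spanned by the finitely many vectors $c(e,e')$ that they determine, and divide by $2n$.
Since $k=O(|c|)$, the bound follows.
\end{proof}

\section{Periodic colorings}

We can now state and prove the closing theorem.

\begin{theorem}[Periodic colorings are dense]\label{thm:main}
Let $m$ be a Markov weight, and let $\sigma_*$ be an admissible coloring of a compact convex set $K_*$.
Then there are a subgroup $\Lambda'<\Lambda$ of finite index, a homomorphism $\rho\colon\Lambda'\to\Gamma$, and an admissible coloring $\sigma$ of $\HH^2$ extending $\sigma_*$, such that
\[ \sigma(\lambda\tau)=\rho(\lambda)\sigma(\tau)\qquad\text{for all }\lambda\in\Lambda',\ \tau\in\cT. \]
\end{theorem}

\begin{remark}
Axiom (M3) cannot be dropped.
The pullback of an aperiodic $\Z^2$-subshift along a surjection $\Lambda\to\Z^2$ has an invariant measure and no periodic point.
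\end{remark}

\begin{proof}
By the two reductions of Section 3, we may assume that $\Gamma$ acts freely on $\cA$ and that $\mu$ is ergodic.
Here we lift $\sigma_*$ and keep the ergodic component containing the lift.
The main claim is that
\begin{equation}\label{eq:claim}
\cP=-\cP.
\end{equation}
We prove it in Steps 1--4 and deduce the theorem in Step 5.

\medskip

Step 1: Separation.
Every vector of $\cC$ is a nonnegative combination of curves, so Lemma \ref{lem:caps} gives $\cC=\cP+V$.
Suppose first that $\cP\cap V$ is a linear subspace.
Given $p\in\cP$, write $-p=p'+v$ with $p'\in\cP$ and $v\in V$.
Then $-v=p+p'$ lies in $\cP\cap V$, so $v$ does too, and $-p\in\cP$.
Thus \eqref{eq:claim} holds in this case.

Suppose instead that $\cP\cap V$ is not a linear subspace.
In finite dimensions, a convex cone that is dense in its span equals its span.
So there is a linear functional $\phi$ on $V$ which is nonnegative on $\cP\cap V$ and does not vanish identically there.
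The extension theorem of M.~Riesz says that such a functional extends to a functional on $\cC$ that is nonnegative on $\cP$, provided $\cC=\cP+V$.
Fix an extension $\phi$.
Applying Lemma \ref{lem:caps} to $c$ and to its reverse gives $|\phi(c)|=O(|c|)$, and hence
\begin{equation}\label{eq:linear}
|\phi(c(e,e'))|=O(|e|+|e'|+1).
\end{equation}
We will show that $\phi(\partial F)\le0$ for every colored surface with $\chi(F)<0$.
Then $\phi$ vanishes on $\cP$, a contradiction.

\medskip

Step 2: Averaging.
Fix a $\Lambda$-equivariant Lipschitz partition of unity $(p_z)_{z\in\cZ}$ on $H$, with $p_z$ supported within $\eta$ of $z$.
For a frame $y$, let $z_T(y)$ be a random element of $\cZ$, equal to $z$ with probability $p_z(ya_T)$.
For $n$ in a compact subset of $N$,
\begin{equation}\label{eq:tv}
\text{the laws of $z_T(y)$ and $z_T(yn)$ differ by $O(e^{-T})$ in total variation.}
\end{equation}

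Suppose that $y_1,\dots,y_k$ have distinct forward endpoints and $T$ is large.
Choose the frames $z_T(y_i)$ independently, and give the convex hull of their gates a random coloring.
This defines a random strip $e_T(y_1,y_2)$ if $k=2$, and a random polygon $Z_T(y_1,\dots,y_k)$ if $k\ge3$.
By (M2), the strip between the $i$th and $j$th gates of the polygon has the law of $e_T(y_i,y_j)$.

Let $h$ be Haar distributed in a fundamental domain for $\Lambda\backslash H$, and put $e_T'=e_T(h,\bar h)$.
Modulo $\Pi$, this random strip has the same law as its reverse.
For a strip $e$ with frames in $\cZ$, define
\[ \psi_T(e)=\E\,\phi(c(e,e_T')). \]
This function is $\Pi$-invariant.
By \eqref{eq:flip} and \eqref{eq:linear},
\begin{equation}\label{eq:psi}
\psi_T(\bar e)=-\psi_T(e)\quad\text{and}\quad|\psi_T(e)|=O(|e|+T).
\end{equation}

We claim that if a hub $Z$ has frames in $\cZ$ and edges $e_1,\dots,e_k$ of length at most $3T$, then
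\begin{equation}\label{eq:hub}
\phi(\partial_0Z)+\sum_{i=1}^k\psi_T(e_i)\ge-C_kTe^{-T}
\end{equation}
for all large $T$, where $C_k$ and the threshold for $T$ depend only on $k$.

To prove this, choose an ideal $k$-gon that is a union of Farey triangles, and number its vertices clockwise.
Let $y_i'$ be a frame based on the Ford horocycle at the $i$th vertex and pointing to that vertex.
Consecutive horocycles are tangent, so there are frames $h_i$ with $y_i'\in h_iN$ and $y_{i+1}'\in\bar h_iN$.
Let $Z'=Z_T(hy_1',\dots,hy_k')$, with $h$ random as above, and let $e_i'$ be its strip from gate $i$ to gate $i+1$.
Haar measure on $\Lambda\backslash H$ is right invariant.
So by \eqref{eq:tv}, the law of $e_i'$ modulo $\Pi$ is within $O(e^{-T})$ of the law of $e_T'$.
By \eqref{eq:linear},
\[ \E\,\phi(c(e_i,e_i'))=\psi_T(e_i)+O(Te^{-T}). \]
For every outcome of $Z'$, Lemma \ref{lem:doubling} gives $\phi(\partial_0Z)+\sum_i\phi(c(e_i,e_i'))\ge0$.
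Taking expectations proves \eqref{eq:hub}.

Next fix $y_1,y_2$ with $y_1^+\ne y_2^+$, and consider
\[ I=\int_{\Lambda\backslash H}\E\,\psi_T(e_T(hy_1,hy_2))\,dh. \]
A half-turn $j\in H$ about a suitable point of the geodesic $y_1^+y_2^+$ exchanges $y_1N$ and $y_2N$.
Substituting $hj$ for $h$ and using \eqref{eq:tv} and \eqref{eq:psi}, we get $I=-I+O(Te^{-T})$.
Hence $I=O(Te^{-T})$, locally uniformly in $(y_1,y_2)$.

Call a triple $\mathbf y=(y_1,y_2,y_3)$ \emph{positive} if its forward endpoints are distinct and in counterclockwise order.
Let $D_T(\mathbf y)$ be the sum of $\psi_T$ over the edges of the random triangle $Z_T(\mathbf y)$.
We have just shown that the mean of $D_T(h\mathbf y)$ is $O(Te^{-T})$.
By \eqref{eq:hub}, every value of $D_T(h\mathbf y)$ is at least $-C_3Te^{-T}$.
Therefore
\[ \int_{\Lambda\backslash H}\E\,|D_T(h\mathbf y)|\,dh=O(Te^{-T}), \]
locally uniformly in $\mathbf y$.
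Write triples as $(h,hs_2,hs_3)$ and apply Fubini's theorem.
Since a compact subset of $H$ is covered by finitely many fundamental domains, every compact set $Q\subset H^3$ of positive triples satisfies
\begin{equation}\label{eq:L1}
\int_Q\E\,|D_T(\mathbf y)|\,d\mathbf y\longrightarrow0\qquad\text{as }T\to\infty.
\end{equation}

\medskip

Step 3: Localization.
We now pass from random triangles to individual ones.
A \emph{random arm} at a colored frame $x$ is obtained as follows.
Choose $y$ in the $\eta$-ball around $x$ according to Haar measure, and let $z=z_T(y)$.
By Lemma \ref{lem:spacing}(2), $\bar x$ and $z$ are opposite.
The arm is the strip between them, with a random coloring conditioned to extend the coloring of $g(x)$.

Attach independent random arms to all the gates of a strip or a hub.
By Lemma \ref{lem:gluing} the result is a colored surface, and it has acute angles at the new gates.
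So the new frames are pairwise opposite, and for a crown their backs contain the geodesic $\ell$.
They therefore span a new strip or hub inside this surface, which we call the \emph{extension}.
Its frames lie in $\cZ$, and its edges have length at most $2T+O(1)$.

For an arbitrary strip $e$, let $\Psi_T(e)$ be the expected value of $\psi_T$ on the extension of $e$.
Then $\Psi_T$ is $\Pi$-invariant and $\Psi_T(\bar e)=-\Psi_T(e)$.
Let $Z$ be a fixed hub with edges $e_i$.
Its extension has the same $\partial_0$, and the $i$th edge of the extension has the law of the extension of $e_i$.
So \eqref{eq:hub} gives
\begin{equation}\label{eq:crown}
\phi(\partial_0Z)+\sum_i\Psi_T(e_i)\ge-o(1)\qquad\text{as }T\to\infty.
\end{equation}

Now let $Z$ be a fixed triangle, with frames $x_1,x_2,x_3$ and coloring $\sigma_Z$.
The frames $y_i$ used for its arms range over a product $Q$ of three closed balls.
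Each $y_i^+$ lies in the closure of the front of $x_i$, so $Q$ consists of positive triples.
Condition on the frames $y_i$ and $z_T(y_i)$.
By (M3), applied at the three gates of $Z$, the coloring of $Z$ together with its arms is a random coloring conditioned to restrict to $\sigma_Z$.
This conditioning event has probability $m(\sigma_Z)>0$, which does not depend on $T$.
By \eqref{eq:L1},
\begin{equation}\label{eq:triangle}
\Bigl|\sum_{i=1}^3\Psi_T(e_i)\Bigr|\le\frac{1}{m(\sigma_Z)\operatorname{vol}(Q)}\int_Q\E\,|D_T(\mathbf y)|\,d\mathbf y\longrightarrow0.
\end{equation}

\medskip

Step 4: Triangulation.
Let $F$ be a colored surface with $\chi(F)<0$.
To prove $\phi(\partial F)\le0$ we may assume that its boundary is geodesic and nonempty.
On each boundary component choose three frames at distinct points, perpendicular to it and pointing outward.
Lift them to $\widetilde F$ and flow them for time $D$.
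There are finitely many orbits of these frames.
So by Lemma \ref{lem:spacing}(1), for large $D$ they are pairwise opposite and have $\widetilde F$ in their backs.
Attach to each boundary geodesic of $\widetilde F$ the convex hull of that geodesic and its gates.

By \eqref{eq:covers}, there is a finite cover $F'$ of $F$ whose boundary degrees are all divisible by $n_0(D+1)!$.
By Lemma \ref{lem:periodic}, the attached regions can then be colored so that they descend to crowns $Z_1,\dots,Z_r$ on the boundary components of $F'$.
The union $F^+=F'\cup Z_1\cup\dots\cup Z_r$ is a colored surface by Lemma \ref{lem:gluing}, and $\sum_j\partial_0Z_j=-\partial F'$.
Summing \eqref{eq:crown} over the crowns gives
\begin{equation}\label{eq:outer}
\phi(\partial F')\le\sum_{e}\Psi_T(e)+o(1),
\end{equation}
where $e$ runs over the edges of all the crowns.

Regard the gates as marked points on the boundary of $F^+$, and choose a triangulation with these points as its vertices.
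Geometrically, this is an invariant ideal triangulation of the convex hull of the forward endpoints of the lifted frames.
Each face lifts to a triple of pairwise opposite frames in counterclockwise order.
Their gates span a triangle in $\widetilde{F^+}$, which is colored by restriction.
Sum $\Psi_T$ over the edges of these finitely many triangles.
Interior edges cancel in pairs, because $\Psi_T$ is $\Pi$-invariant and changes sign under reversal.
What remains is the sum in \eqref{eq:outer}, which therefore tends to $0$ by \eqref{eq:triangle}.
Thus $\phi(\partial F')\le0$.
Since $\partial F'$ is a positive multiple of $\partial F$, we have the contradiction required in Step 1.
This proves \eqref{eq:claim}.

\medskip

Step 5: Closing.
Choose an ideal polygon containing $K_*$ in its interior, and frames $y_1,\dots,y_k$ pointing to its vertices.
For large $T$, choose $z_i\in\cZ$ within $\eta$ of $y_ia_T$.
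The convex hull of their gates contains $K_*$, and we extend $\sigma_*$ to it to obtain a polygon $Z$.
Let $F$ be given by Lemma \ref{lem:doubling} for two copies of $Z$.
A closed geodesic of $F$ crosses each gate, so the limit set of $F$ meets the closure of the front of each $z_i$.
These fronts shrink to the points $y_i^+$ as $T\to\infty$.
Hence, for large $T$, the universal cover of the convex core of $F$ contains $K_*$.

By \eqref{eq:claim} we have $-\partial F\in\cP$.
Lemma \ref{lem:closing} gives a closed colored surface containing a finite cover of the convex core of $F$.
Develop it so as to extend the developing map of that core.
We obtain an admissible coloring $\sigma$ of $\HH^2$ extending $\sigma_*$.
It is invariant under a subgroup of $\Lambda\times\Gamma$ that projects isomorphically onto a cocompact subgroup $\Lambda'<\Lambda$.
Then $\Lambda'$ has finite index, and this subgroup is the graph of the required homomorphism $\rho$.
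\end{proof}

\section{Surface subgroups}

We first apply Theorem \ref{thm:main} to buildings whose apartments are hyperbolic spaces, and then reduce the general case to this one.

\begin{theorem}[Periodic planes]\label{thm:planes}
Let $W$ be the reflection group of a compact Coxeter polytope in $\HH^n$, where $n\ge2$, and let $\Gamma$ act geometrically on a building $\Delta$ of type $W$.
Then $\Gamma$ contains an undistorted subgroup isomorphic to the fundamental group of a closed orientable surface of genus at least $2$.
If $n=2$, then every finite set of chambers that lies in an apartment also lies in an apartment on which such a subgroup acts cocompactly.
\end{theorem}

\begin{proof}
Take $P$, $\cT$ and $\Lambda$ as in \S\ref{sec:planes}.
By Lemmas \ref{lem:consistency} and \ref{lem:cut}, $m$ is a Markov weight.
By Theorem \ref{thm:main}, any isometric map $\cT(K_*)\to\Delta$ extends to an isometric map $\sigma\colon\cT\to\Delta$ that is equivariant for some $\rho\colon\Lambda'\to\Gamma$.
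For a fixed tile $\tau$ and all $\lambda\in\Lambda'$,
\[ |\delta(\sigma(\tau),\rho(\lambda)\sigma(\tau))|=|\delta(\tau,\lambda\tau)|. \]
The group $\Lambda'$ acts cocompactly on the totally geodesic plane $P$, so the right side is comparable to the word length of $\lambda$.
It is positive for $\lambda\ne1$.
Hence $\rho$ is an injective quasi-isometric embedding.
If $n=2$, then $\cT=W$ and the image of $\sigma$ is an apartment.
The last assertion follows by taking $K_*$ to be a large ball.
\end{proof}

\begin{theorem}[Surface subgroups of building lattices]\label{thm:trichotomy}
Let $\Gamma$ act geometrically on a locally finite building of finite rank.
Then $\Gamma$ is virtually free, or contains $\Z^2$, or contains an undistorted closed surface group of genus at least $2$.
In particular, if $\Gamma$ is hyperbolic and not virtually free, then it contains a quasiconvex closed surface subgroup.
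\end{theorem}

\begin{proof}
We follow the case division used for Coxeter groups in \cite{GLR04}.
Let $\mathcal G$ be the graph on $S$ in which $s$ and $t$ are joined when $st$ has finite order.
For $J\subset S$, a residue of type $J$ is an isometrically embedded building of type $W_J$.
Its stabilizer acts geometrically on it, since an element of $\Gamma$ taking one of its chambers to another preserves it.
In particular, that stabilizer is undistorted in $\Gamma$.

Suppose first that $\mathcal G$ has no induced cycle of length at least $4$, and that every clique generates a finite group.
We show by induction on $|S|$ that $\Gamma$ is virtually free.
If $\mathcal G$ is complete, then the building and $\Gamma$ are finite.
Otherwise $\mathcal G$ is separated by a clique $J_0$, possibly empty \cite{Dir61}.
So $W=W_{J_1}*_{W_{J_0}}W_{J_2}$ for proper subsets $J_1,J_2$ of $S$.
For such a splitting, the graph whose vertices are the residues of types $J_1$ and $J_2$, and whose edges are the residues of type $J_0$, is a tree \cite{HP03}.
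The group $\Gamma$ acts on it with finite quotient and finite edge stabilizers.
The vertex stabilizers are virtually free by induction, so $\Gamma$ is virtually free.

In the remaining cases, let $J$ be an induced cycle of length at least $4$, or a minimal clique generating an infinite group.
In the first case $W_J$ is the reflection group of a compact Euclidean or hyperbolic polygon.
In the second, Lann\'er's theorem \cite[\S6.9]{Dav08} says that it is the reflection group of a compact Euclidean or hyperbolic simplex of dimension $|J|-1\ge2$.
Passing to a residue and its stabilizer, we may assume that $W=W_J$.
The hyperbolic case is Theorem \ref{thm:planes}.

The Euclidean case is classical, compare \cite{BB95}, and we recall the argument.
Let $t\in W$ be a translation parallel to no wall.
Then $|t^n|=n|t|$ for $n\ge0$, and $\conv(\langle t\rangle)=W$.
Apply the pigeonhole principle to the image of $\langle t\rangle$ in an apartment.
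After replacing $t$ by a power, we find a chamber $x$ and $\gamma\in\Gamma$ with $\delta(x,\gamma x)=t$.
By (B1) and (B2), the map $t^n\mapsto\gamma^nx$ extends uniquely to an isometric map $\sigma\colon W\to\Delta$, and $\sigma(tw)=\gamma\sigma(w)$.
For every translation $u\in W$, the pair $(\sigma(u),\gamma)$ satisfies the same equation as $(x,\gamma)$ and determines the same apartment $\sigma(W)$.
There are finitely many $\Gamma$-orbits of pairs satisfying this equation, where $\Gamma$ acts on the second coordinate by conjugation.
So the stabilizer of $\sigma(W)$ acts properly and cocompactly on this Euclidean space, and it contains $\Z^2$.

Finally, a hyperbolic group does not contain $\Z^2$, and its undistorted subgroups are quasiconvex.
\end{proof}

\begin{example}
The $23$ torsion-free groups studied in \cite{KV17} act on buildings whose chambers are hyperbolic triangles with all angles $\pi/4$, and whose vertex links are the generalized quadrangle of order $(2,2)$.
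Every panel has three chambers, so an isometric map whose domain is cut by $r$ walls has weight $2^{-r}$.
By Theorem \ref{thm:planes}, each of these groups has a dense set of periodic apartments, although most have none of genus two.

For a torsion-free type-preserving lattice $\Gamma$ in such a building, a periodic apartment has a finite certificate.
It consists of a triangulated closed surface with all vertices of degree $8$, and a cellular map to $\Gamma\backslash\Delta$ that takes triangles isomorphically to triangles and does not fold along any edge.
By (B1), this local condition implies that the lifted map is isometric.
A closed orientable surface of genus $g$ tiled in this way has $16(g-1)$ triangles, so each genus can be searched exhaustively.
Theorem \ref{thm:planes} shows that the search through increasing genus always terminates.
\end{example}

\end{document}
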